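\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\af}{\mathbb{A}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\jj}{\mathcal{J}}
\newcommand{\kk}{\Bbbk}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title[Effective boundedness of elliptic Calabi--Yau varieties]{Effective boundedness of elliptic Calabi--Yau varieties with a section, with optimal growth}
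\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an elliptic Calabi--Yau $n$-fold with a rational section, which is not of product-type, is birational to a hypersurface of degree at most $(2n)^{n2^{n+6}}$. The growth is optimal: over a slightly larger class, the best bound $D(n)$ satisfies $\log_2\log_2D(n)=n+O(\log n)$. We deduce an explicit bound for the number of families up to isomorphism in codimension one. The degree bound extends to klt Calabi--Yau pairs with a polarized fibration of any relative dimension.
\end{abstract}

\maketitle

\section{Introduction}

A class of $n$-dimensional complex projective varieties is birationally bounded exactly when its members are birational to hypersurfaces of bounded degree in $\pp^{n+1}$. For Calabi--Yau manifolds of dimension $n\geq3$ the existence of such a bound is an open problem. A bound does exist in the presence of an elliptic fibration. The aim of this paper is to determine its size when the fibration has a section.

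Gross \cite{Gro94} proved birational boundedness for elliptic Calabi--Yau threefolds over a rational base. Di Cerbo and Svaldi \cite[Theorem 1.1]{DCS21} considered terminal varieties with $K\equiv0$ which are not of product-type and have an elliptic fibration with a rational section. They showed that in dimension at most $5$ these form finitely many families up to isomorphism in codimension one. With Birkar \cite{BDCS24}, they then treated every dimension, for fixed index and rationally connected base. Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFG25} removed the section for irreducible Calabi--Yau varieties and allowed abelian fibres. See \cite{JJZ25} for polarized fibres, and \cite{FHS25,FX26,Xu26} for boundedness up to isomorphism. These theorems are qualitative, and the explicit bounds we are aware of concern particular invariants in low dimension, see \cite{Lee26}.

Our main result makes the theorem of Di Cerbo and Svaldi effective in all dimensions.

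\begin{theorem}\label{elliptic}
Let $n\geq2$ and $p\geq1$ be integers, and put $D=(2np)^{n2^{n+6}}$. Let $Y\to Z$ be an elliptic fibration such that
\begin{enumerate}
\item $Y$ is a terminal projective $n$-fold with $pK_Y\sim0$,
\item the fibration is not split, and
\item the fibration has a rational section.
\end{enumerate}
Then $Y$ is birational to a hypersurface of degree at most $D$ in $\pp^{n+1}$. Up to isomorphism in codimension one, these varieties $Y$ belong to at most $2^{(2D)^{2n+4}}$ families.
\end{theorem}

Here a \emph{family} is a flat projective morphism to a smooth connected variety, all of whose fibres are terminal with $K\equiv0$. Split fibrations are defined in Definition~\ref{split}. Condition (2) holds if $Y$ is not of product-type in the sense of \cite{DCS21}, and also if $Y$ is a Calabi--Yau manifold. If one only assumes $K_Y\equiv0$, then $p$ can be chosen to depend only on $n$. This is \cite[Corollary 1.5]{DCS21} in the setting of that paper, and in general it is the recent index theorem of OpenAI, see \cite[Theorem 1.8]{HLS26}. Our proofs use neither of these results.

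The growth of $D$ cannot be improved.

\begin{theorem}\label{optimal}
Let $D(n)$ be the smallest bound on the degree that is valid for all $Y$ as in Theorem~\ref{elliptic} with $p=1$. Then
\[
\tfrac12\cdot2^{2^{n-1}/(n+1)}\leq D(n)\leq(2n)^{n2^{n+6}}.
\]
In particular, $\log_2\log_2D(n)=n+O(\log n)$.
\end{theorem}

The upper bound has little to do with elliptic curves. We call an integral Weil divisor $N$ a \emph{polarization} if $|N|$ defines a birational map onto its image.

\begin{theorem}\label{main}
Let $(X,B)$ be a projective klt pair of dimension $n\geq2$ with $p(K_X+B)\sim0$. Let $X\to Z$ be a contraction which is not split, and whose generic fibre has a polarization of volume at most $d$ defined over $\cc(Z)$. Then a $\qq$-factorial terminal model of $(X,B)$ has a polarization of volume at most
\[
\bigl((2np)^{60n}\,d\bigr)^{2^{\dim Z+1}}.
\]
\end{theorem}

By a \emph{Calabi--Yau manifold} we mean a simply connected projective manifold $Y$ with $K_Y\sim0$ and $H^i(Y,\oo_Y)=0$ for $0<i<\dim Y$.

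\begin{corollary}\label{manifolds}
Put $D=(3d(2n)^{60n})^{2^n}$. A Calabi--Yau manifold of dimension $n\geq2$ having a genus one fibration with a multisection of degree at most $d$ is birational to a hypersurface of degree at most $D$. Up to isomorphism in codimension one, these manifolds belong to at most $2^{(2D)^{2n+4}}$ families.
\end{corollary}

We do not bound $d$ itself, so we do not obtain an effective form of \cite{EFG25}. Nor do we treat the split fibrations with rationally connected base that are allowed in \cite{BDCS24}.

\subsection{Strategy of the proof}
Following \cite{DCS21}, we break the base into a tower of Mori fibre spaces. We may then work over a Fano variety $G$ of Picard rank one. The task is to show that each dimension of $G$ at worst squares the volume, roughly speaking. The BAB theorem and the ACC for log canonical thresholds are not used.

The first step bounds orders of vanishing by an almost linear function of the volume. As in Fujino--Mori \cite{FM00}, a threshold gives an eigenvalue of monodromy, so its denominator is controlled by a Betti number. We bound that Betti number linearly in the volume by viewing a coordinate ring as a module over the Weyl algebra, in the manner of Bernstein.

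The second step lifts a polarization from $G$ to the total space by Viehweg's fibre product method \cite{Vie95}.

The third step bounds $G$. A large gap between two successive minima of $-K_G$, in the sense of Ambro--Ito \cite{AI20}, produces a rational fibration of $G$ with fibres of small degree. This idea goes back to \cite{EKL95,HK03,Nak05}; a recent version is \cite[Lemma 3.2]{HLS26}. Applied above those fibres, the first step forces the fibration to be almost holomorphic, which is impossible in Picard rank one. The use of thresholds on covering subvarieties of bounded degree is modelled on Birkar's work \cite{Bir19}. We note that exponents of order $2^n$ also govern anticanonical volumes \cite{BDY26}.

\begin{example}
The bound in Theorem~\ref{main} has to depend on $d$. For $e\geq2$, a K3 surface with Picard lattice $\left(\begin{smallmatrix}0&e\\e&0\end{smallmatrix}\right)$ has a genus one fibration over $\pp^1$. All its big divisors are nef, so their volumes are multiples of $2e$.
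\end{example}

Preliminary material is collected in \S\ref{prelim}. The first step occupies \S\ref{orders} and the other two occupy \S\ref{fano}. The results stated above are proved in \S\S\ref{proofs}--\ref{corproofs}.

\section{Preliminaries}\label{prelim}

\subsection{Conventions}
We fix $n\geq2$ and $p\geq1$, and set
\[
\fc=(2np)^{12n},\qquad\gamma=1+1/n.
\]
A \emph{Calabi--Yau pair} is a projective klt pair $(X,B)$ of dimension at most $n$ with $p(K_X+B)\sim0$. We write $A(v)$ for the log discrepancy of a divisorial valuation $v$. The pair is \emph{terminal} if all exceptional divisors have log discrepancy $>1$.

For a nonzero rational $q$-canonical form $\theta$ and a prime divisor $E$ on a smooth model, put $A_\theta(\operatorname{ord}_E)=1+\operatorname{ord}_E(\theta)/q$. Extended by homogeneity, this function is compatible with finite field extensions. We have $A=A_\omega$, where $\omega$ is a $p$-canonical form with $\dv\omega=-pB$. A top form $\theta$ is holomorphic on the smooth projective models if and only if $A_\theta>0$.

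We regard $H^0(N)$ as a space of rational functions, and define $\vol(N)$ by the growth of $h^0(aN)$. On a point the volume is $1$. A prime divisor is \emph{exceptional} for a contraction if its image has codimension at least $2$.

The letter $\kk$ denotes a countable subfield of $\cc$. Varieties over $\kk$ are geometrically integral, and we study them through their base change to $\cc$. A complex point is \emph{$\kk$-generic} if it lies on no proper closed subset defined over $\kk$. Any two $\kk$-generic points are conjugate under $\operatorname{Aut}(\cc/\bar\kk)$.

\subsection{Multiplier ideals}
Let $(X,B)$ be a projective klt pair, $L$ a $\qq$-Cartier Weil divisor, and $\Delta\geq0$ a $\qq$-Cartier $\qq$-divisor. For a log resolution $\mu\colon X'\to X$, put
\[
\jj(L,\Delta)=\mu_*\oo_{X'}\bigl(\lceil K_{X'}+\mu^*(L-K_X-B-\Delta)\rceil\bigr)\subset\oo_X(L).
\]
This sheaf equals $\oo_X(L)$ where $(X,B+\Delta)$ is klt, and equals $\jj(\Delta)\otimes\oo_X(L)$ at smooth points outside $B$. If $L-K_X-B-\Delta$ is nef and big, it has no higher cohomology, by Nadel vanishing.

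\begin{lemma}\label{nadel}
Let $j=\dim X$. Assume that $-(K_X+B)$ is nef and that $L$ is ample, with Seshadri constant $>4j$ at very general points. If $\Delta\sim_\qq cL$ with $c\leq\frac12$, then $\jj(L,\Delta)$ is globally generated at every smooth point $x\notin B$ with $\epsilon(L,x)>4j$. In particular $L$ is a polarization.
\end{lemma}

\begin{proof}
On the blow-up of $x$, the class $\frac14L-jE$ is ample. Let $\Delta'$ be the image of a general $\qq$-divisor in it. The sheaf $\jj(L,\Delta+\Delta')$ agrees with $\jj(L,\Delta)$ away from $x$, and by Skoda's theorem \cite[\S9.6]{Laz04} it lies in $\fm_x\jj(L,\Delta)$. Its $H^1$ vanishes, so Nakayama's lemma gives the first assertion. To separate $x$ from a second point $x'$, take for $\Delta$ the analogue of $\Delta'$ at $x'$.
\end{proof}

\subsection{Successive minima}
Let $G$ be a normal projective variety of dimension $j$ and $H$ an ample $\qq$-divisor, both defined over $\kk$. Fix a $\kk$-generic point $x$. Let $Z_x(t)$ be the common zero locus of all sections of Cartier multiples $qH$ with multiplicity $>qt$ at $x$. Set
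\[
t_i=\inf\{t:\dim_xZ_x(t)\geq i\},\qquad\Pi_c=t_1\cdots t_c.
\]
Then $\epsilon(H,x)=t_1\leq\dots\leq t_j$. Parts (1) and (2) below are known \cite{EKL95,Nak05,AI20}. We recall the proofs since (3) depends on them.

\begin{lemma}\label{minima}
\begin{enumerate}
\item If $Z\ni x$ is a component of $Z_x(t)$ and $\sigma\in H^0(qH)$, then $\mult_Z\sigma\geq\mult_x\sigma-qt$.
\item $H^j\leq j!\,\Pi_j$.
\item Suppose that $0<c<j$ and $t_{c+1}>4t_c$. Then there is a dominant rational map $\phi\colon G\dashrightarrow S$ over $\kk$ such that the closure $C$ of the fibre through $x$ is a $c$-dimensional irreducible component of $Z_x(2t_c)$. Moreover, $H^c\cdot C\leq3^jj!\,\Pi_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The sections with multiplicity $\geq a$ at $x$ have a basis defined over $\kk(x)$. Applying a $\kk$-derivation of $\kk(x)$ to the coefficients lowers the multiplicity at $x$ by at most one. So all such derivatives of order $<a-qt$ vanish on $Z$. The $\kk$-closure of $\{x\}\times Z$ in $G\times G$ contains the diagonal, hence dominates both factors. The multiplicity along it can therefore be computed in either direction \cite[Lemma 2.1]{EKL95}.

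(2) We claim that the sections with multiplicity $>qT$ at $x$ have codimension at most
\begin{equation}\label{count}
(qT+1)\prod_{i<j}\bigl(q\min(t_i,T)+1\bigr)
\end{equation}
in $H^0(qH)$. Letting $T$ decrease to $t_j$ then gives (2).

Let $E$ be the space of initial forms of degree $a\leq qT$ of sections of $qH$, in variables $y_1,\dots,y_j$. For $i<j$ choose $t_i'>t_i$ and an $i$-dimensional subvariety of $Z_x(t_i')$ through $x$. By (1), the forms in $E$ have multiplicity $\geq a-qt_i'$ along its tangent cone. By Borel's fixed point theorem, we can simultaneously degenerate $E$ to a space spanned by monomials, and these cones to cycles supported on $\{y_{i+1}=\dots=y_j=0\}$. Multiplicities do not drop, so the exponent of $y_i$ in each monomial is at most $qt_i'$. Summing over $a$ proves the claim.

(3) Put $t=2t_c$. Both $Z_x(t)$ and $Z_x(2t)$ have dimension $c$ at $x$. Let $C\ni x$ be a $c$-dimensional component of the former, hence of the latter, and let $x'\in C$ be very general. By (1), $Z_{x'}(t)\subset Z_x(2t)$, and the second set coincides with $C$ near $x'$. So $C$ is the only $c$-dimensional component of $Z_{x'}(t)$ through $x'$. By conjugacy the same uniqueness holds at $x$, so $C$ is defined over $\kk(x)$. The Chow point of $C$ defines $\phi$, which is constant along $C$.

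Let $z_0,\dots,z_c$ be general sections of a very ample multiple $lH$. Then $M=\{z_1=\dots=z_c=0\}$ meets $C$ transversally in $l^cH^c\cdot C$ points, which are isolated in $M\cap Z_x(2t)$. By (1), the Seshadri constant of $H|_M$ at this set of points is at least $t$. Hence, for rational $t'<t$ and large divisible $q$, the space $H^0(qH)$ surjects onto the sum of the rings $\oo_M/\fm^{qt'}$ at these points. Lift a basis of this sum, and multiply the lifts by the monomials of degree $q/l$ in the $z_i$. The scheme defined by $I_C^{qt'}$ is flat over $\af^c$ at our points, via $(z_i/z_0)$, so the products are linearly independent modulo $I_C^{qt'}$ at the generic point of $C$. Their number is asymptotic to
\[
\frac{q^j\,t'^{\,j-c}\;H^c\cdot C}{(j-c)!\,c!}.
\]
On the other hand, by (1), sections of $2qH$ with multiplicity $>3qt$ at $x$ have multiplicity $>qt$ along $C$. By \eqref{count}, the number of products is at most $(1+o(1))q^j\,2^c\Pi_c\,(3t)^{j-c}$. Let $t'$ tend to $t$.
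\end{proof}

\begin{lemma}\label{system}
Assume in addition that $H$ is a Weil divisor, that $t_1>4j$, and that $(G,B)$ is klt with $-(K_G+B)$ nef for some $B$ over $\kk$. For $T<t_j$ there is a subspace $\fb_T\subset H^0(H)$ whose common zero locus near $x$ is contained in $Z_x(T)$. Its members have multiplicity $\geq T/2-j$ at $x$, and multiplicity $\geq(T-t)/2-j$ along each component of $Z_x(t)$ through $x$.
\end{lemma}

\begin{proof}
Choose $q$ such that the sections of $qH$ with multiplicity $>qT$ at $x$ cut out $Z_x(T)$. Let $\Delta_T\sim_\qq H/2$ be $1/2q$ times the divisor of a general such section, and put $\fb_T=H^0(\jj(H,\Delta_T))$. Now apply Lemmas~\ref{nadel} and~\ref{minima}(1).
\end{proof}

\subsection{Birational models of fibrations}

\begin{lemma}\label{lift}
Let $(X,B)$ be a $\qq$-factorial terminal Calabi--Yau pair and $X\to T$ a contraction. Let $T'$ be a normal projective variety birational to $T$, each of whose prime divisors is dominated by a prime divisor of $X$. Then some small $\qq$-factorial modification $X'$ of $X$ maps to $T'$. Moreover, there is a $\qq$-factorial birational contraction $X''$ of $X'$ over $T'$, with the same generic fibre and no exceptional divisors over $T'$.
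\end{lemma}

\begin{proof}
Take a log resolution $W\to X$ mapping to $T'$, with a klt boundary $\Delta$ such that $K_W+\Delta\sim_\qq E\geq0$, where the support of $E$ is the exceptional divisor over $X$. The general fibre over $T'$ has a good minimal model. By \cite[Theorem 2.12, Corollary 2.9]{HX13}, an MMP over $T'$ therefore ends with a good minimal model $X'$. It contracts only components of $E$.

The transform of $E$ is the pullback of an effective divisor $E^c$ on a birational model $T^c\to T'$, and $E^c$ is ample over $T'$. Our hypothesis shows that $E^c$ is exceptional over $T'$, so $E^c=0$ by the negativity lemma. Thus $X'$ is a small modification of $X$. To obtain $X''$, repeat the argument on $X'$, adding to the boundary a small multiple of the sum of the exceptional divisors over $T'$.
\end{proof}

\begin{definition}\label{split}
A contraction $X\to Z$ from a Calabi--Yau pair is \emph{split} if some crepant birational $\qq$-factorial terminal Calabi--Yau pair has a contraction without exceptional divisors onto a klt variety $T$, where $\dim T>0$, $K_T\equiv0$ and $\cc(T)\subset\cc(Z)$.
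\end{definition}

\begin{lemma}\label{criterion}
Let $Y$ be terminal with $K_Y\equiv0$, and let $Y\to Z$ be split, with $\dim Z<\dim Y$ and $T$ as above. Then $Y$ is of product-type. If $Y$ has no nontrivial quasi-\'etale cover, then a resolution of $T$ carries a nonzero holomorphic top form.
\end{lemma}

\begin{proof}
The variety $Y'$ that maps to $T$ is isomorphic to $Y$ in codimension one. By \cite[Lemma 2.27]{DCS21}, a contraction onto such a $T$ makes it of product-type. Since $Y'\to T$ has no exceptional divisors, the index one cover of $T$ pulls back to a connected quasi-\'etale cover of $Y'$. If this is trivial, then $K_T\sim0$, and so $T$ is canonical.
\end{proof}

\begin{lemma}\label{tower}
Let $(X,B)$ be a $\qq$-factorial terminal Calabi--Yau pair, and let $X\to T$ be a contraction which is not split, with $\dim T>0$. Then $T'$ in Lemma~\ref{lift} can be chosen $\qq$-factorial and klt, with a Mori fibre space structure $T'\to T_1$.
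\end{lemma}

\begin{proof}
The canonical bundle formula \cite[Theorem 4.1]{Amb05} gives a klt pair $(T,B_T)$ with $K_T+B_T\sim_\qq0$, whose boundary dominates the discriminant on every model. Each exceptional divisor of $X\to T$ therefore induces a divisor over $T$ of log discrepancy $\leq1$. By \cite[Corollary 1.4.3]{BCHM}, there is a $\qq$-factorial model $\tilde T$ extracting exactly these divisors, and its crepant boundary is effective. If this boundary were zero, Lemma~\ref{lift} would show that $X\to T$ is split. So $K_{\tilde T}$ is not pseudo-effective, and a $K_{\tilde T}$-MMP ends with the required $T'$.
\end{proof}

\section{Orders of vanishing on Calabi--Yau pairs}\label{orders}

\subsection{Charts and monodromy}

\begin{definition}
A \emph{chart} of dimension $m$ is an affine scheme $U$ with an \'etale map $(z_1,\dots,z_m)\colon U\to\af^m$ and an increasing exhaustive filtration $(W_a)_{a\geq0}$ of $\oo(U)$ by finite-dimensional subspaces, such that
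\[
1\in W_0,\qquad z_i\in W_1,\qquad W_aW_b\subset W_{a+b},\qquad\partial_iW_a\subset W_{a+1}.
\]
Here $\partial_i=\partial/\partial z_i$. The \emph{volume} of the chart is $\liminf m!\dim W_a/a^m$.
\end{definition}

A connected component of a chart is a chart of no larger volume. Replacing $W_a$ by $W_{ka}$ multiplies the volume by $k^m$.

\begin{lemma}\label{charts}
Let $U$ be a chart of dimension $m$ and volume at most $V$.
\begin{enumerate}
\item The Betti number $b_m(U)$ is at most $V$.
\item For $g\in W_1$ and $k\geq1$, the cover $w^k=g$ of $\{g\neq0\}$ is a chart of volume at most $4^mkV$, whose first filtered piece contains $W_1$ and $1/g$.
\item If $U$ is irreducible and $h\in W_1$ is nonconstant, then the fibres of $h$ on a dense open subset of $U$ are charts of dimension $m-1$ and volume at most $5^mV$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the algebraic de Rham theorem, $H^m(U,\cc)=\oo(U)/\sum\partial_i\oo(U)$. Identify this quotient with $\cc^b$, let $\ell$ be the quotient map, and define
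\[
\Phi\colon\oo(U)\to\cc[[\xi_1,\dots,\xi_m]]^b,\qquad\Phi(f)=\sum_\beta\ell(z^\beta f)\,\xi^\beta/\beta!.
\]
Then $\Phi(z_if)=\partial_{\xi_i}\Phi(f)$ and $\Phi(\partial_if)=-\xi_i\Phi(f)$. The span of the image over the fraction field of $\cc[[\xi]]$ is stable under the $\partial_{\xi_i}$, so its reduced echelon basis is constant. A constant linear form that kills the image also kills $\ell$, so the span is everything. Choose $f_1,\dots,f_b\in W_{a_0}$ with independent images. The functions $\partial^\beta f_i$ are then linearly independent over $\cc$, whence $\dim W_{a_0+a}\geq b\binom{a+m}{m}$.

(2) Use $W'_a=\sum_{|i|\leq ka}w^iW_{2a}$, which is contained in $\sum_{0\leq i<k}w^ig^{-a}W_{4a}$. The condition on derivatives follows from $\partial_l(w^i)=\frac ikw^{i-k}\partial_lg$.

(3) We may assume that $g=\partial_mh\in W_2$ is nonzero. On $\{g\neq0\}$, the functions $z_1,\dots,z_{m-1}$ are \'etale coordinates on each fibre, with derivations $\partial_i-(\partial_ih/g)\partial_m$. The images of $g^{-2a}W_{5a}$ make the fibre a chart. Let $d_a$ be the dimension of the image of $W_a$ on the fibre $h=c$. Multiplication by $h-c$ is injective, so $d_a\leq\dim W_a-\dim W_{a-1}$. Summing over $a$ gives $\liminf(m-1)!\,d_a/a^{m-1}\leq V$.
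\end{proof}

\begin{proposition}\label{monodromy}
Let $U$ be an irreducible chart of dimension $m\geq1$ and volume at most $V$, and put $b=5^mV$. Let $\theta\neq0$ be a holomorphic top form on a smooth projective model of $U$. Then
\[
-v(h)\leq4n\,b^\gamma A_\theta(v)
\]
for every $h\in W_1$ and every divisorial valuation $v$.
\end{proposition}

\begin{proof}
We may assume that $h$ is nonconstant. Choose a smooth projective model $\bar U$ on which $h$ is a morphism to $\pp^1$ and $\dv\theta+h^*\infty$ has simple normal crossing support. Let $t>0$ be the minimum of $A_\theta(E)/\mult_E(h^*\infty)$ over the components $E$ of $h^*\infty$. Then $A_\theta(v)\geq-t\,v(h)$ for all $v$. It suffices to show that the denominator $e$ of $t$ is at most $4nb^\gamma$.

Put $\zeta=1/h$, and let $U_\zeta\subset\bar U_\zeta$ be the dense open parts of the fibres provided by Lemma~\ref{charts}(3). Over a small punctured disc, let $\mathbb V$ be a complement of the kernel of
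\[
H^{m-1}(\bar U_\zeta,\qq)\to H^{m-1}(U_\zeta,\qq)
\]
as a polarized variation of Hodge structure. The kernel contains no holomorphic top forms, so $\eta=\theta/d\log\zeta$ is a section of the bundle attached to $\mathbb V$. By Lemma~\ref{charts}(1), the rank of $\mathbb V$ is at most $b$.

By Fubini's theorem, the integral $\int\|\eta\|^2|\zeta|^{-2u}|d\zeta/\zeta|^2$ converges near $0$ exactly when $u<t$. By Schmid's norm estimates \cite[\S6]{Sch73}, the Hodge metric is comparable, up to powers of $|\log|\zeta||$, to one in which a frame of Deligne's extension is orthogonal with norms $|\zeta|^\alpha$, where the $\exp(-2\pi i\alpha)$ are the eigenvalues of the monodromy. Hence $t$ is congruent modulo $\mathbb Z$ to one of the $\alpha$. As $\mathbb V$ is defined over $\qq$, Euler's function satisfies $\varphi(e)\leq b$. The elementary bounds $e\leq2\varphi(e)^2$ and $e/\varphi(e)\leq1+\log_2e$ now give $e\leq2b\log_2(2b)\leq4nb^\gamma$.
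\end{proof}

\subsection{Polarized pairs}
For a divisorial valuation $v$, let $w_v(N)$ be the maximum of $v(\sigma/\sigma')$ over nonzero $\sigma,\sigma'\in H^0(N)$. We first show that one multiple of a polarization controls all the others.

\begin{lemma}\label{multiples}
Let $N\geq0$ be a $\qq$-Cartier polarization on a Calabi--Yau pair, and put $n_1=5n(n+2)$. Then $w_v(aN)\leq a\,\fc\,(w_v(n_1N)+A(v))$ for all $a\geq1$.
\end{lemma}

\begin{proof}
Passing to the ample model \cite{BCHM} changes neither the sections nor $A$, so we may assume that $N$ is ample. Put $j=\dim X$ and $L=5nN$. Since $|N|$ is birational, the successive minima $t_i$ of $L$ are at least $5n$. Let $M\geq0$ be the pole divisor of $H^0(L)$ on a resolution where it is free.

For $T_i$ slightly smaller than $t_i$, choose general members of $\fb_{T_j},\dots,\fb_{T_1}$, in this order. By Lemma~\ref{system}, $x$ is isolated in their intersection, and their multiplicities there are at least $T_i/4$. With Lemma~\ref{minima}(2), we get
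\[
M^j\geq4^{-j}\Pi_j\geq L^j/(4^jj!).
\]
Since $M^{j-1}\cdot L\leq L^j$, Siu's inequality \cite[Theorem 2.2.15]{Laz04} shows that $\fc M-L$ is big. Hence $w_v(aN)\leq w_v(aL)\leq a\fc\sup v(\Delta)$, where the supremum is over $0\leq\Delta\sim_\qq M$.

Fix such a $\Delta$. Pass to a log resolution on which $v$ is a divisor, with crepant boundary $\Gamma$. For $k\geq2$, the divisor $kM-\lfloor\Gamma+\Delta\rfloor$ has no higher cohomology, by Kawamata--Viehweg vanishing. Its Euler characteristic is a polynomial of degree $j$ in $k$, so it has a section $\sigma\neq0$ for some $k\leq j+2$. As $B\geq0$, we have $\sigma\in H^0(kL)$, and
\[
v(\sigma)+k\,v(M)>v(\Delta)-A(v).
\]
Some element of $H^0(kL)$ has value $-k\,v(M)$. Thus $v(\Delta)\leq w_v(n_1N)+A(v)$.
\end{proof}

We need the resulting estimate for the fibres of a rational fibration, which need not be Calabi--Yau. The setting, over $\kk$, is as follows. Let $(X,B)$ be a Calabi--Yau pair with a $\qq$-Cartier polarization $N\geq0$. Let $X\dashrightarrow S$ be a dominant map to a smooth projective variety, possibly a point. For a $\kk$-generic $s\in S$, let $X_s\subset X$ be the closure of the fibre. We assume that
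\begin{enumerate}
\item[(a)] $X_s$ is irreducible of dimension $m\geq1$, and its ideal is generated at its generic point by elements of $H^0(N)$;
\item[(b)] the image of $H^0(aN)$ in $\cc(X_s)$ has dimension at most $(V+o(1))a^m/m!$.
\end{enumerate}
By conjugacy, these conditions do not depend on $s$.

\begin{theorem}\label{estimate}
In this setting, the following hold with $\Theta=\fc^3V^\gamma$.
\begin{enumerate}
\item Suppose that the centre of $v$ on $S$ contains $s$. If $\sigma,\sigma'\in H^0(N)$ are nonzero and $\sigma|_{X_s}\neq0$, then $v(\sigma/\sigma')\leq\fc V^\gamma A(v)\leq\Theta A(v)$.
\item If $v$ is defined over $\bar\kk$ and dominates $S$, then $w_v(aN)\leq a\,\Theta A(v)$ for all $a\geq1$.
\end{enumerate}
\end{theorem}

\begin{proof}
{\bf Step 1.} \emph{We construct a chart with function field $\cc(X_s)$.}

Choose $y_1,\dots,y_l,z_1,\dots,z_m\in H^0(N)$ which are \'etale coordinates on $X$ at the generic point $\xi$ of $X_s$, with $X_s$ defined there by the $y_i$. Let $\theta=dy\wedge dz$. A wedge of logarithmic differentials has at most simple poles, so $R=\dv\theta+(n+1)N$ is effective. Put
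\[
E=p\bigl(2R+2B+(n+1)N\bigr)\sim_\qq3p(n+1)N.
\]
Then $\xi\notin E$, and $u=\theta^p/\omega$ lies in $H^0(E)$. A partial derivative of $f\in H^0(aE)$ is obtained by replacing one factor of $\theta$ by $df$ and dividing by $\theta$. Its poles are therefore bounded by $aE+E_{\rm red}+R\leq(a+1)E$.

The ring $\mathcal R=\bigcup_aH^0(aE)$ is normal, and it is finitely generated by \cite[Corollary 1.1.2]{BCHM} applied to $(X,B+\epsilon E)$. At any closed point, Taylor expansion maps its completion onto the power series ring in our coordinates. Both are domains of the same dimension, so this is an isomorphism. Thus $\operatorname{Spec}\mathcal R$ is \'etale over $\af^{l+m}$, and it agrees with $X$ near $\xi$. Let $U$ be the component of $\{y=0\}$ through $\xi$, filtered by the images of the $H^0(aE)$. By (b), this is a chart of volume at most $(3p(n+1))^mV$.

\smallskip
{\bf Step 2.} \emph{We prove an estimate on the fibre.}

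Over $\bar\kk$, take a smooth projective model $W$ of the extension on which $\omega$ has a $p$-th root $\omega_1$. Then $\omega_1$ is a holomorphic top form. We may assume that $W$ maps to $S$, and that $H^0(N)$ generates a line bundle $M$ on $W$. The fibre $W_s$ is smooth, and each of its components is obtained from $X_s$ by adjoining a $p$-th root of $u$. Let $D_\sigma\in|M|$ be the divisor of $\sigma$. We claim that, for $0<\eta<1/(\fc V^\gamma)$,
\begin{equation}\label{allforms}
H^0\bigl(W_s,(K_{W_s}+M)\otimes\jj(\eta D_\sigma|_{W_s})\bigr)=H^0(W_s,K_{W_s}+M).
\end{equation}

Fix a component of $W_s$ and a divisorial valuation $v'$ on it. Regard a nonzero section of $K_{W_s}+M$ as a rational form $\theta'$. Take general $\sigma_1\in H^0(N)$ and general $\sigma_2$ in the span of $H^0(N)\cdot H^0(N)$. The divisor of $\sigma_2$ in $|2M|$ is smooth, so $\theta''=\theta'/\sqrt{\sigma_2}$ is holomorphic on the double cover. The condition imposed on $\theta'$ at $v'$ by the multiplier ideal reads
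\[
A_{\theta''}(v')>\eta\,v'(\sigma/\sigma_1).
\]
Starting from $U$, use Lemma~\ref{charts}(2) to adjoin $u^{1/p}$, $\sqrt{\sigma_2}$ and $1/\sigma$, and then replace $W_a$ by $W_{2a}$. Proposition~\ref{monodromy} applies to $h=\sigma_1/\sigma$ with
\[
b\leq2p\,\bigl(640\cdot3p(n+1)\bigr)^mV\leq(2np)^{7n}V.
\]
Since $4nb^\gamma\leq\fc V^\gamma$, the claim follows.

\smallskip
{\bf Step 3.} \emph{We pass from the fibre to the total space.}

The bundle $M$ is free, and big on each component of $W_s$. So the direct image of $K_W+M$ commutes with base change at $s$. By the Ohsawa--Takegoshi theorem, every section on the left of \eqref{allforms} extends over a neighbourhood of $s$ to a section of $(K_W+M)\otimes\jj(\eta D_\sigma)$. By Nakayama's lemma these extensions generate the direct image. Hence $\omega_1\otimes\sigma_1$ lies in the multiplier ideal near $W_s$, for every $\sigma_1\in H^0(N)$. Taking $\sigma_1$ general, we get $A(v)>\eta\,v(D_\sigma)\geq\eta\,v(\sigma/\sigma')$. This proves (1).

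In (2), the maximum defining $w_v(n_1N)$ is attained by sections defined over $\bar\kk$, and these do not vanish on $X_s$. Part (1), applied to $n_1N$, gives $w_v(n_1N)\leq\fc\,n_1^{n+1}V^\gamma A(v)$. Since $n_1^{n+1}\leq\fc/2$, Lemma~\ref{multiples} completes the proof.
\end{proof}

\section{Fibrations over Fano varieties of Picard rank one}\label{fano}

The following is the inductive step in the proof of Theorem~\ref{main}.

\begin{theorem}\label{step}
Let $(X,B)$ be a Calabi--Yau pair, $f\colon X\to G$ a contraction, and $N$ a $\qq$-Cartier Weil divisor on $X$, all defined over $\kk$. Assume that
\begin{enumerate}
\item $G$ is a klt Fano variety of dimension $j\geq1$, whose class group over $\kk$ has rank one,
\item $f$ has no exceptional divisors, and
\item $N$ is $f$-nef and restricts to a polarization of volume at most $V$ on the generic fibre.
\end{enumerate}
Then $X$ has a polarization $N'$ over $\kk$ with $\fc^5\vol(N')\leq(\fc^5V)^{(2+1/n)^j}$.
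\end{theorem}

\begin{proof}
Let $x\in G$ be $\kk$-generic, $F=f^{-1}(x)$ and $r=\dim F$. We have $\epsilon(-K_G,x)\leq2j$, since otherwise Nadel vanishing would give a global function separating two points. So some integral multiple $H$ of $-K_G$ satisfies $4j<\epsilon(H,x)\leq6j$. By Lemma~\ref{nadel}, $H$ is a polarization, and we choose it effective. Let $t_1,\dots,t_j$ be its successive minima.

By (2), $f^*H$ is integral. Adding a multiple of it to $N$, we may assume that
\[
\delta:=\frac{N^{r+1}\cdot(f^*H)^{j-1}}{(r+1)\,N^r\cdot(f^*H)^j}\in(0,1].
\]
By the base point free theorem, $N$ is $f$-semiample. We put
\[
\lambda=\lfloor\fc^3V^\gamma\rfloor+2,\qquad N'=N+2\lambda f^*H,\qquad V_c=\fc V\lambda^c\,\Pi_c\quad(1\leq c\leq j).
\]

\smallskip
{\bf Step 1.} \emph{The stable base locus of $N+(\lambda-1)f^*H$ does not meet $F$.}

For $r=0$ we have $N\sim_\qq\delta f^*H$, so assume $r>0$. Put $\tau=1/(\lambda-1)$. Apply Theorem~\ref{estimate}(2) to $F$, with $S$ a point; any given valuation is defined over some countable field. Since $N|_F$ is semiample, we find that $(F,B|_F+\tau\Delta)$ is klt for every $0\leq\Delta\sim_\qq N|_F$.

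For large divisible $k$, let $\mathcal V=f_*\oo_X(kN)$, of rank $\rho$, and write $\det\mathcal V\sim_\qq k\rho\delta_kH$. Riemann--Roch over a very general complete intersection curve in $G$ shows that $\delta_k\to\delta$. Fix $k$ with $\delta_k>0$.

Let $X'\to X$ be a log resolution with crepant boundary $B_1-E$, where $B_1,E\geq0$ have no common component. Let $G^\circ$ be a smooth open set, with complement of codimension $\geq2$, over which $X'$ is flat and $\mathcal V$ is locally free. The $\rho$-fold fibre product $Y^\circ$ of $X'$ over $G^\circ$ is integral and Gorenstein. A superscript $i$ will denote pullback from the $i$-th factor. The inclusion $\det\mathcal V\subset\mathcal V^{\otimes\rho}$ defines an effective divisor $\Gamma\sim k\sum N^i-\det\mathcal V$ on $Y^\circ$. For $\Delta^\circ=\sum B_1^i+\frac\tau k\Gamma$, we have
\begin{equation}\label{product}
K_{Y^\circ/G^\circ}+\Delta^\circ\sim_\qq\sum_i(E+P)^i,\qquad P=\tau N-f^*(K_G+\tau\delta_kH).
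\end{equation}

On a product of klt pairs, the log canonical threshold of an exterior product of line bundles is the minimum of the thresholds of the factors \cite[\S8]{KP17}. Hence $F^\rho$, with the product boundary plus $\frac\tau k\Gamma$, is klt. Let $Y$ be a log resolution of a compactification of $Y^\circ$, mapping to a resolution $\bar G$ of $G$. Let $\Delta_Y$ be the positive horizontal part of the crepant boundary defined by $\Delta^\circ-\sum E^i$. Then $(Y,\Delta_Y)$ is klt. By \cite[Theorem 1.1]{Fuj17}, the direct image of $q(K_{Y/\bar G}+\Delta_Y)$ is weakly positive for divisible $q$. Its generic fibre is $H^0(F,q\tau N)^{\otimes\rho}$.

Over $G^\circ$, the divisor $\Delta_Y$ is at most the pullback of $\Delta^\circ$, and pluricanonical forms on $Y$ are regular on the Gorenstein variety $Y^\circ$. So sections of multiples of $K_{Y/\bar G}+\Delta_Y$ give sections of multiples of \eqref{product}. Take the sections supplied by weak positivity after an arbitrarily small ample twist, restrict them to the diagonal, and push them down to $X$. For each rational $\epsilon>0$, we obtain sections of a multiple of $P+\epsilon f^*H$ without common zeros on the generic fibre. They are defined outside the preimage of a subset of codimension $2$ in $G$, so by (2) they extend to $X$. Since $\delta_k>0$ and $H+K_G$ is semiample, the assertion follows.

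\smallskip
{\bf Step 2.} \emph{The divisor $N'$ is a polarization, and we may assume that $N'\geq\lambda f^*H$.}

Let $L=N+\lambda f^*H$. Take a general $\qq$-divisor $\Delta_0\sim_\qq L-f^*H$, and a general $\qq$-divisor $\Delta_x\sim_\qq H/2$ with multiplicity $j$ at $x$. Put $\Delta=(1-\epsilon)\Delta_0+f^*\Delta_x$. For small $\epsilon>0$, the divisor $L-\Delta$ is nef and big. By Step 1, $F$ is a connected component of the non-klt locus of $(X,B+\Delta)$, and sections of $\jj(L,\Delta)$ vanish on $F$. Every section of $N|_F$ extends to a neighbourhood of $F$, because $x$ is $\kk$-generic. Nadel vanishing therefore shows that $H^0(X,L)\to H^0(F,N|_F)$ is surjective. In particular we may take $L$ effective. As $H$ is a polarization, so is $N'=L+\lambda f^*H$.

\smallskip
{\bf Step 3.} \emph{Let $C\ni x$ be a subvariety of dimension $c\geq1$ with $H^c\cdot C\leq3^jj!\,\Pi_c$, and let $X_C$ be the component of $f^{-1}(C)$ dominating $C$. Then the image of $H^0(aN')$ in $\cc(X_C)$ has dimension at most $(V_c+o(1))a^{r+c}/(r+c)!$.}

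By \cite{BCHM}, we can choose $q$ such that the section ring of $qN'$ is generated in degree one. By Step 1, the map $g$ defined by $|qN'|$ is regular near $F$. The Chow forms of the images of the fibres define a rational map from $G$ to a projective space. It is defined over $\kk$ and regular at $x$, and it is given by a linear system without fixed part, of class $\kappa H$ say. For a curve $\ell\subset G$ through a $\kk$-generic point, the degree of this map on $\ell$ equals the degree of the cycle $g_*X_\ell$.

If $\ell$ is a general complete intersection curve, it avoids the base locus of this system. Moreover $N'$ is nef on $X_\ell$, since it is $f$-nef and has no horizontal base locus. Hence $\kappa H\cdot\ell\leq(qN')^{r+1}\cdot X_\ell$, that is,
\[
\kappa\leq q^{r+1}(r+1)(\delta+2\lambda)\,N^r\cdot F\leq3n\lambda\,q^{r+1}N^r\cdot F.
\]
On a resolution of $X_C$ where $g$ is regular, put $M=g^*\oo(1)$ and $a_i=M^{r+i}\cdot(f^*H)^{c-i}$. Then $a_0=q^r(N^r\cdot F)(H^c\cdot C)$. Taking for $\ell$ a very general complete intersection curve in $C$ gives $a_1\leq\kappa\,H^c\cdot C$. By the Khovanskii--Teissier inequalities,
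\[
M^{r+c}=a_c\leq a_0(a_1/a_0)^c\leq q^{r+c}\,V(3n\lambda)^c\,H^c\cdot C\leq q^{r+c}V_c.
\]
Since $H^0(aqN')$ restricts into $H^0(aM)$, the assertion follows. By Lemma~\ref{minima}(2) we may take $C=G$, so
\begin{equation}\label{volume}
\vol(N')\leq V_j.
\end{equation}

\smallskip
{\bf Step 4.} \emph{For $1\leq c<j$, put $\Theta=\fc^3V_c^\gamma$ and $T=17n\Theta/\lambda$. Then $t_{c+1}\leq T$.}

Suppose that $t_{c+1}>T$. As $T>4t_c$, Lemma~\ref{minima}(3) gives $\phi\colon G\dashrightarrow S$, with $S$ smooth and projective, and a fibre $C$ over $s=\phi(x)$.

We check that Theorem~\ref{estimate} applies to $X\dashrightarrow S$ and $N'$, with constant $\Theta$. Condition (b) is Step 3. For (a), the divisor $\Delta_T$ from the proof of Lemma~\ref{system} has multiplicity $>j$ along $C$, and near the generic point of $C$ it is klt away from $C$. Scaled down to its log canonical threshold there, it has multiplier ideal $I_C$ at that point. Lemma~\ref{nadel} gives generators in $H^0(H)\subset H^0(N')$.

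Let $\pi\colon X'\to X$ be a log resolution of $(X,B)$ and $f^*|H|$, defined over $\kk$, with a morphism $\psi\colon X'\to S$. The fibre $X'_s$ is smooth and irreducible, and $\pi(X'_s)=X_C$. For $0\neq\sigma\in H^0(H)$, let $D_\sigma$ be the pullback to $X$ of $\dv\sigma+H$.

\smallskip
{\bf Claim.} \emph{Suppose that the centre of $v$ on $S$ contains a $\kk$-generic point $s'$, and that $\sigma$ does not vanish on the fibre over $s'$. Then $v(D_\sigma)\leq2\Theta A(v)/\lambda$.}

Let $\Phi$ be the fixed part of the pullback of $|H|$ to $X'$, and let $v_0$ be the valuation of a component of $\Phi$ that dominates $S$. Choose $0\neq\sigma_1\in H^0(H)$, and a section $\sigma_2$ of a free multiple $qH$ that does not vanish on the centre of $v_0$. Both $\sigma_1^{q\lambda}$ and $\sigma_2^\lambda$ lie in $H^0(qN')$. So Theorem~\ref{estimate}(2) gives
\[
v_0(\Phi)\leq v_0(\sigma_1^q/\sigma_2)/q\leq\Theta A(v_0)/\lambda.
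\]
The other components of $\Phi$ miss $X'_{s'}$. Near this fibre, the crepant boundary plus $(\lambda/\Theta)\Phi$ thus has simple normal crossings and coefficients $\leq1$. Hence $v(\Phi)\leq\Theta A(v)/\lambda$. For general $\sigma_1$ we have $v(D_\sigma)=v(\Phi)+v(\sigma/\sigma_1)$. The claim follows from Theorem~\ref{estimate}(1) applied to $\sigma^\lambda$ and $\sigma_1^\lambda$.

\smallskip
The members of $\fb_T$ have multiplicity at least $(T-2t_c)/2-j\geq T/8$ along $C$. Put $\eta=8j/T<1$, and note that $2\eta\Theta/\lambda<1$. Let $X''\to X'$ be a log resolution of $\fb_T$ which dominates the blow-up of $X'_s$, and let $E_0$ be the divisor given by that blow-up. For general $\sigma\in\fb_T$, let $\Gamma$ be the crepant boundary of $(X,B+\eta D_\sigma)$ on $X''$. Write $\lfloor\Gamma\rfloor=Q-P$ with $P,Q\geq0$ without common components. Then $P$ is exceptional over $X$. The coefficient of $E_0$ in $\Gamma$ is at least $1-(j-c)+j\geq2$.

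Let $v$ be the valuation of a component of $Q$ whose image $S_1\subset S$ contains $s$. Then $A(v)\leq\eta\,v(D_\sigma)$ for all $\sigma\in\fb_T$. Suppose that $\dim S_1>0$. Then $\phi^{-1}(S_1)$ has dimension $>c$ at $x$, while the zero locus of $\fb_T$ has dimension $\leq c$ there. So some $\sigma\in\fb_T$ is nonzero at a $\kk$-generic point of $\phi^{-1}(S_1)$, which contradicts the Claim. Therefore $Q=Q_s+Q'$, where $Q_s$ lies over $s$ and $Q'$ misses the fibre over $s$.

Fix $z\in X_C$, and let $s_1,\dots,s_{j-c}$ be local parameters of $S$ at $s$. By relative Kawamata--Viehweg vanishing, $\oo_X$ surjects onto the direct image of $\oo_Q(P)$. Since $Q_s$ and $Q'$ are disjoint, there are $y_i\in\oo_{X,z}$ such that $y_i-\psi^*s_i$ vanishes to order at least $2$ along $E_0$. This means that
\[
y_i-\psi^*s_i\in(\psi^*s_1,\dots,\psi^*s_{j-c})^2
\]
along $X'_s\cap\pi^{-1}(z)$. On a curve in $\pi^{-1}(z)$ that meets $X'_s$, all the $y_i$ vanish. By Nakayama's lemma the $\psi^*s_i$ vanish on it too. As $\pi^{-1}(z)$ is connected, it lies in $X'_s$.

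It follows that a nonconstant function $h\in\kk(S)$ is regular at every point of $X_C$. But its pole divisor on $G$ is ample by (1), so it meets $C$. By (2), its pole divisor on $X$ is the pullback of this one, so it meets $X_C$. This contradiction completes Step 4.

\smallskip
{\bf Step 5.} \emph{Conclusion.}

Put $V_0=V$. Since $t_1\leq6n$, we have $V_1\leq\fc^5V_0^{1+\gamma}$. For $1\leq c<j$, Step 4 gives
\[
V_{c+1}=V_c\,\lambda\,t_{c+1}\leq17n\,\fc^3V_c^{1+\gamma}.
\]
So $\fc^5V_{c+1}\leq(\fc^5V_c)^{2+1/n}$ for $0\leq c<j$, and the theorem follows from \eqref{volume}.
\end{proof}

\section{Proof of the Theorems}\label{proofs}

\begin{proof}[Proof of \ref{main}]
Polarizations lift along birational contractions $X_1\dashrightarrow X_2$ without increase of volume. Indeed, given $N_2$, take the smallest $N_1$ with $H^0(N_2)\subset H^0(N_1)$; its pushforward is at most $N_2$. We may therefore assume that $(X,B)$ is $\qq$-factorial and terminal.

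Suppose that $X\to T$ is not split, that $\dim T>0$, and that the generic fibre has a polarization $N$ of volume at most $V$. Take $T'\to T_1$ from Lemma~\ref{tower}, and $X'$, $X''$ from Lemma~\ref{lift}. Extend $N$ to $X''$ and run an $N$-MMP over $T'$. It terminates by \cite{BCHM}, and it does not change the sections of multiples of $N$ on the generic fibre.

All these data are defined over a countable algebraically closed field $\kk_0$. Embed $\kk=\kk_0(T_1)$ in $\cc$, and apply Theorem~\ref{step} to the generic fibres over $T_1$. After lifting, the generic fibre of $X'\to T_1$ has a polarization of volume $V'$ with
\[
\fc^5V'\leq(\fc^5V)^{(2+1/n)^{\dim T-\dim T_1}}.
\]
The contraction $X'\to T_1$ is again not split. Starting with $T=Z$, we repeat this until the base is a point. Since $(2+1/n)^{\dim Z}\leq2^{\dim Z+1}$, the theorem follows.
\end{proof}

It remains to turn a bound on the degree into a bound on the number of families. We replace Noetherian induction by iterated discriminants, using fibrations by pointed lines as in the approach of de Jong and Bogomolov--Pantev to resolution.

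\begin{proposition}\label{families}
Up to isomorphism in codimension one, the terminal projective $n$-folds with $K\equiv0$ that are birational to hypersurfaces of degree at most $D$ belong to at most $2^{(2D)^{2n+4}}$ families.
\end{proposition}

\begin{proof}
{\bf Step 1.} \emph{We stratify the space of equations.}

Let $g_{n+1}\in\cc[x_1,\dots,x_{n+1}]$ be irreducible of degree $\delta_{n+1}$, where $2\leq\delta_{n+1}\leq D$. Suppose that $g_i\in\cc[x_1,\dots,x_i]$ has been defined, and that its total degree $\delta_i$ equals its degree in $x_i$. Let $e_i$ be the number of its distinct roots in $x_i$. Let $R_i$ be the first nonzero principal subresultant of $g_i$ and $\partial g_i/\partial x_i$, and for $i>1$ put $g_{i-1}=x_{i-1}(x_{i-1}-1)R_i$. Successive linear changes of coordinates ensure the condition on degrees at each stage. We have $2\leq\delta_{i-1}\leq2\delta_i^2$, and so $2\delta_i\leq(2D)^{2^{n+1-i}}$.

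Put $E=(2D)^{2^{n+1}}$ and $M=(D+1)^{n+1}$. There are at most $E^2$ possible lists $(\delta_i,e_i)$. The equations with a given list form an open subset of an affine set, defined in at most $M$ variables by polynomials of degree at most $\prod2\delta_i\leq E$. By B\'ezout's inequality there are at most $E^{M+2}\leq2^{(2D)^{2n+4}}$ irreducible components in all. Let $S$ be a resolution of a component that contains the equation of one of our varieties. It suffices to construct one family over $S$.

\smallskip
{\bf Step 2.} \emph{The hypersurfaces over $S$ are fibrewise birational to a smooth projective family.}

Put $U_0=S$ and $U_i=\{g_i\neq0\}\subset U_{i-1}\times\af^1$. The reduced zero set of $g_i$ is finite \'etale over $U_{i-1}$, of degree $e_i\geq2$. Call a relative projective compactification \emph{toroidal} if it is, locally analytically, the product of $S$ with a torus embedding. By Abhyankar's lemma, this property is preserved by normalization in a finite \'etale cover of the interior.

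We show by induction that $U_i$ has a finite \'etale Galois cover with an equivariant toroidal compactification. Enlarge such a cover of $U_{i-1}$ until the roots of $g_i$ become sections. Together with $\infty$, they make $\pp^1$ a pointed curve. This extends uniquely to a stable pointed curve over the toroidal compactification \cite{Moc99}, and the total space is the required compactification for $U_i$.

The hypersurface $\{g_{n+1}=0\}$ is finite \'etale over $U_n$. It is therefore an open subset of $\mathcal T/\Gamma$, where $\mathcal T$ is toroidal and $\Gamma$ is a finite group acting over $S$. Functorial resolution respects local products with $S$, so it makes $\mathcal T$ smooth over $S$, equivariantly. Linearizing the stabilizers, we see that the quotient by $\Gamma$ is then locally a product with $S$. Its functorial resolution $\mathcal X$ is smooth over $S$.

\smallskip
{\bf Step 3.} \emph{We pass to a relative minimal model.}

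One fibre of $\mathcal X$ has a good minimal model with $K\equiv0$. By \cite[Theorem 1.2]{HMX18} and \cite[Corollary 2.9]{HX13}, an MMP over $S$ ends with a good minimal model $\mathcal Y$. By invariance of plurigenera, all fibres of $\mathcal X$ have Kodaira dimension $0$.

Given $s\in S$, let $H_i$ be the pullbacks of $\dim S$ general divisors through $s$. Near $s$, our program is also an MMP for the dlt pair $(\mathcal X,\sum H_i)$. The components of $\mathcal Y_s$ are lc centres of the resulting dlt pair. Discrepancies strictly increase over the modified locus, so $\mathcal Y_s$ is normal, irreducible and birational to $\mathcal X_s$. As $\mathcal Y$ is Cohen--Macaulay, it is flat over $S$ with reduced fibres.

By adjunction, discrepancies do not decrease from $\mathcal X_s$ to $\mathcal Y_s$, and they strictly increase over the modified locus. So $\mathcal Y_s$ is terminal. Its canonical divisor is semiample of Kodaira dimension $0$, hence numerically trivial. Finally, birational terminal minimal models are isomorphic in codimension one.
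\end{proof}

\begin{proof}[Proof of \ref{elliptic}]
Three times the section is a polarization of volume $3$ on the generic fibre. Theorem~\ref{main} gives a polarization of volume at most $(3(2np)^{60n})^{2^n}\leq D$. Its image has degree at most $D$, and so does a general projection to $\pp^{n+1}$. The count of families is Proposition~\ref{families}.
\end{proof}

\begin{proof}[Proof of \ref{optimal}]
Only the lower bound remains. We use a hypersurface studied by Esser, Totaro and Wang \cite{ETW22}. Let $s_0=2$ and $s_{i+1}=s_0\cdots s_i+1$ be Sylvester's sequence. Put $m=s_0\cdots s_n\geq2^{2^n}$ and
\[
X=\{x_0^2+x_1^3+x_2^7+\dots+x_n^{s_n}+z^m=0\}\subset\pp(m/s_0,\dots,m/s_n,1).
\]
It is well formed and quasi-smooth, and the weights add up to $m$. So $X$ is canonical with $K_X\sim0$.

Projection to $(x_2:\dots:x_n:z)$ is a rational elliptic fibration with a section and a rational base. It is defined outside a finite set, so the exceptional divisors of its normalized graph dominate the base. The holomorphic top form has no horizontal zeros, because the fibres have genus one. Hence the graph is crepant over $X$. Let $Y$ be a terminalization of it.

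The punctured affine cone over $X$ is smooth, and it is simply connected by Milnor's theorem. By purity of the branch locus, $X$ has no nontrivial quasi-\'etale cover, and so neither has $Y$. Since the base is rational, Lemma~\ref{criterion} shows that the fibration is not split.

Consider the image of the rational cohomology in degree $n$ of a smooth projective model of $Y$ in $\varinjlim H^n(U,\qq)$, the limit being over dense open sets $U$. Birational automorphisms act on this image, and its complexification contains the nonzero class of the top form. Multiplying each $x_i$ by a primitive $s_i$-th root of unity multiplies that form by a primitive $m$-th root of unity. Therefore $b_n(U)\geq\varphi(m)\geq\sqrt{m/2}$ for every smooth $U$ birational to $Y$.

Suppose that $Y$ is birational to $\{P(z_1,\dots,z_n,y)=0\}$, with $P$ irreducible of degree at most $D$ and $P_y\neq0$. The open set $U=\{P_y\neq0\}$ is a chart, where $W_a$ consists of the functions $f/P_y^{2a}$ with $\deg f\leq2Da$. Its volume is at most $D(2D)^n$. By Lemma~\ref{charts}(1), $(2D)^{n+1}\geq\sqrt m\geq2^{2^{n-1}}$, as required.
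\end{proof}

\section{Proof of the Corollary}\label{corproofs}

\begin{proof}[Proof of \ref{manifolds}]
A simply connected manifold $Y$ has no nontrivial quasi-\'etale cover. If the fibration were split, Lemma~\ref{criterion} would give a nonzero holomorphic form on $Y$ of degree $\dim T$, where $0<\dim T<n$. This is impossible on a Calabi--Yau manifold. Three times the multisection is a polarization of volume at most $3d$ on the generic fibre. Now apply Theorem~\ref{main} with $p=1$, and then Proposition~\ref{families}.
\end{proof}

\end{document}
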